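\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand{\GG}{{\cal G}}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\scol}{\mathrm{scol}}
\DeclareMathOperator{\reach}{\mathrm{reach}}
\DeclareMathOperator{\tw}{\mathrm{tw}}

\title{On optimal weighted separators and fractional fragility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k>0$ and let $G$ be a graph whose depth-$r$ minors have density $O(r^k)$. We prove that for any costs on the vertices,
$G$ has a balanced separator that carries at most a $1/t$ fraction of the total cost, apart from
$O(t^{2k+1}\log^{2k}t)$ exceptional vertices. The bound is optimal up to a constant factor, and its independence of $|V(G)|$
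confirms a conjecture of Dvořák. We also disprove his stronger conjecture that classes with polynomial expansion are
fractionally treewidth-fragile.
\end{abstract}

A set $C$ of vertices of an $n$-vertex graph $G$ is a \emph{balanced separator} if no component of $G-C$ has more than $\tfrac23n$ vertices.
Planar graphs~\cite{lt79} and graphs from any proper minor-closed class~\cite{ast} have balanced separators of size $O(\sqrt n)$,
and Plotkin, Rao and Smith~\cite{plotkin} showed that excluding shallow minors is enough for a sublinear bound.
A \emph{depth-$r$ minor} of $G$ is a minor whose branch sets induce subgraphs of radius at most $r$. We write $\nabla_r(G)$ for the largest
\emph{density} $|E(M)|/|V(M)|$ of such a minor $M$. The \emph{expansion of $G$ is bounded by $f$} if $\nabla_r(G)\le f(r)$ for all $r\ge0$,
and a class has \emph{polynomial expansion} if one polynomial $f$ works for all its members. By a theorem of Dvořák and Norin~\cite{dn},
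a hereditary class has polynomial expansion exactly when it has balanced separators of size $O(n^{1-\varepsilon})$ for some $\varepsilon>0$.

We study separators whose vertices have different prices, using the terminology of~\cite{weighted}.
Let $w,\rho:V(G)\to\mathbb{R}_0^+$ be a \emph{weight assignment} and a \emph{cost assignment}, extended to sets and subgraphs by summation.
A set $C$ is a \emph{$w$-balanced separator} if all components of $G-C$ have weight at most $\tfrac23w(G)$.
A star with an expensive center shows that every balanced separator may cost a constant fraction of $\rho(G)$, so a few vertices
have to be exempted. The set $C$ is \emph{$(\rho/t)$-cheap with $q$ outliers} if $\rho(C\setminus Z)\le\rho(G)/t$ for some $Z\subseteq C$ with $|Z|\le q$.
Dvořák proposed that the number of outliers need not grow with the graph.

\begin{conjecture}[Dvořák~\cite{onsubsep,weighted}]\label{conj-main}
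For each class $\GG$ with polynomial expansion there is a function $q$ such that for all $G\in\GG$, all cost assignments $\rho$ and
all integers $t\ge1$, some balanced separator of $G$ is $(\rho/t)$-cheap with $q(t)$ outliers.
\end{conjecture}

To our knowledge, the best previous bounds are the following two, where $\log^{(a)}$ is the $a$-times iterated logarithm.
Throughout, $\log$ has base $2$.

\begin{theorem}[Dvořák~\cite{onsubsep,weighted}]\label{thm-old}
For each class $\GG$ with polynomial expansion and each integer $a\ge0$ there is a polynomial $q$ such that for every $n$-vertex graph $G\in\GG$,
cost assignment $\rho$ and integer $t\ge1$, some balanced separator of $G$ is $(\rho/t)$-cheap with
$\min\bigl(q(t\log n),\exp(q(t))\log^{(a)}n\bigr)$ outliers.
\end{theorem}

Our main result proves Conjecture~\ref{conj-main}, with $q$ bounded by a polynomial and for arbitrary weights.
Let $\eta(G,t)$ be the least $q$ such that for all $w$ and $\rho$, the graph $G$ has a $w$-balanced separator that is $(\rho/t)$-cheap with $q$ outliers.

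\begin{theorem}\label{thm-poly}
For all real $c,k>0$ there exists $c'$ such that every graph $G$ with expansion bounded by $c(r+1)^k$ satisfies
$$\eta(G,t)\le c'\,t^{2k+1}\log^{2k}t\qquad\text{for every integer $t\ge2$.}$$
\end{theorem}

The bound is tight, including the power of the logarithm, already for unit weights and costs.

\begin{theorem}\label{thm-lower}
For every $k>0$ there exist $c,c''>0$ with the following property. For each sufficiently large integer $t$, there is a graph
with $n=\Theta(t^{2k+2}\log^{2k}t)$ vertices and with expansion bounded by $c(r+1)^k$, all of whose balanced separators have size at least
$n/t+c''\,t^{2k+1}\log^{2k}t$.
\end{theorem}

The same arguments show how far the assumption of Conjecture~\ref{conj-main} can be relaxed.

\begin{theorem}\label{thm-subexp}
If $f(r)=2^{o(r)}$, then there is a function $q$ such that $\eta(G,t)\le q(t)$ for every graph $G$ with expansion bounded by $f$ and every $t\ge1$.
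For each $\gamma>0$, this is false for $f(r)=250\cdot2^{\gamma r}$.
\end{theorem}

The results of~\cite{weighted} on edge separators and distance-$r$ separators use the weighted separator theorem only as a black box. Hence,
by Theorem~\ref{thm-poly}, their exceptional sets can also be taken of size polynomial in $t$.
There is a consequence for ordinary separators as well. Taking unit costs and $t=\Theta\bigl((n/\log^{2k}n)^{1/(2k+2)}\bigr)$ in
Theorems~\ref{thm-poly} and~\ref{thm-lower} gives the following.

\begin{corollary}\label{cor-unweighted}
For fixed $c,k>0$, every $n$-vertex graph with expansion bounded by $c(r+1)^k$ has a balanced separator of size
$O\bigl(n^{1-\frac1{2k+2}}\log^{\frac k{k+1}}n\bigr)$. If $c$ is large enough in terms of $k$, this is optimal up to a constant factor.
\end{corollary}

The bound that follows from~\cite{plotkin} is $O\bigl((n\log n)^{1-\frac1{2k+2}}\bigr)$. Conroy, Le and Spalding-Jamieson~\cite{cls}
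recently obtained separators of the optimal size $O(h\sqrt n)$ in $K_h$-minor-free graphs, and they asked whether their method, which we use below,
helps for polynomial expansion. The tightness of the exponent of $n$ was left open in~\cite{note}. There, the least exponent of expansion
compatible with separators of size $\Omega(n^{1-\varepsilon})$, where $0<\varepsilon<\tfrac12$, is placed between $\tfrac1{2\varepsilon}-1$
and $\tfrac1{2\varepsilon}-\tfrac12$. Theorem~\ref{thm-lower} shows that the first value is correct.

Conjecture~\ref{conj-main} was introduced as a weakening of another one. A class $\GG$ is \emph{fractionally treewidth-fragile} if there is a function $g$
such that for each $G\in\GG$ and $t\ge1$, some random set $X\subseteq V(G)$ always satisfies $\tw(G-X)\le g(t)$ and contains each vertex with probability at most $1/t$.
For any cost assignment $\rho$, some outcome then has $\rho(X)\le\rho(G)/t$.

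\begin{conjecture}[Dvořák~\cite{twd}]\label{conj-frag}
Every class with polynomial expansion is fractionally treewidth-fragile.
\end{conjecture}

This holds for proper minor-closed classes and under the additional assumption of bounded maximum degree, see~\cite{twd,weighted}.
We show that it fails in general, even for polylogarithmic expansion.
Given a linear ordering $\prec$ of $V(G)$, let $\reach^\prec_r(v)$ consist of the vertices $u\preceq v$ that are joined to $v$ by a path of length at most $r$
whose internal vertices are all greater than $v$. The \emph{strong $r$-coloring number} $\scol_r(G)$ is the minimum over all orderings of $\max_v|\reach^\prec_r(v)|$.

\begin{theorem}\label{thm-frag}
For every $0<\varepsilon<1$ there exists $c$ such that for every integer $d\ge1$, there is a graph $G$ with a positive cost assignment $\rho$ such that
\begin{itemize}
\item $\scol_r(G)\le c\log^6(r+2)$ for every $r\ge0$, and
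\item $\tw(G[Y])\ge d$ for every $Y\subseteq V(G)$ with $\rho(Y)>\varepsilon\rho(G)$.
\end{itemize}
\end{theorem}

We have $\nabla_r(G)\le\scol_{4r+1}(G)$. Indeed, in any depth-$r$ minor, take the branch set whose $\prec$-minimum $v$ is largest; every adjacent branch set
meets $\reach^\prec_{4r+1}(v)$, which bounds the minimum degree of the minor. Thus Theorem~\ref{thm-frag} with $\varepsilon=1/3$ disproves Conjecture~\ref{conj-frag}, and with it
Conjecture~1.3 of~\cite{munaro}, which implies it. Since every $n$-vertex graph $H$ has $\tw(H)=\scol_n(H)-1$, see~\cite{covcol}, all $n$-vertex subgraphs
of our examples even have treewidth $O(\log^6n)$. We will also see that there is no counterexample with $\scol_r=o(\log r)$.
Let us remark that a recent preprint~\cite{scol}, which we know only from excerpts, characterizes polynomial expansion by polynomial strong coloring numbers.
We do not use this result.

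\section{Distances and walks in expanders}

For a set $X$ of vertices of a graph $H$, let $X^r$ be the set of vertices at distance at most $r$ from $X$, and let $N_H(X)=X^1\setminus X$.
Let $t\ge1$ be an integer and let $\mu$ be a cost assignment with $\mu(H)=1$. We call $H$ a \emph{$(\mu,t)$-expander} if
$\mu(N_H(X))\ge\mu(X)/t$ whenever $\mu(X)\le1/2$. As $(1+1/t)^t\ge2$, in such a graph every set $X$ and integer $a\ge0$ satisfy
\begin{equation}\label{eq-grow}
\mu(X^{at})>1/2\qquad\text{or}\qquad\mu(X^{at})\ge2^a\mu(X).
\end{equation}
This gives the usual bound on distances, as in~\cite{plotkin,weighted}.

\begin{lemma}\label{lemma-dist}
Let $H$ be a $(\mu,t)$-expander and let $b\ge1$ be an integer. Any two sets $X,Y\subseteq V(H)$ with $\mu(X),\mu(Y)\ge2^{-b}$ are at distance at most $2tb$.
\end{lemma}
\begin{proof}
By (\ref{eq-grow}), both $X^{tb}$ and $Y^{tb}$ have cost greater than $1/2$, so they intersect.
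\end{proof}

The next lemma is a weighted form of the short hitting walk theorem of Conroy, Le and Spalding-Jamieson~\cite{cls}, who treat uniform $\mu$.
We prove it in the Appendix.

\begin{lemma}\label{lemma-walk}
Let $H$ be a connected $(\mu,t)$-expander and let $U_1,\ldots,U_m\subseteq V(H)$ satisfy $\mu(U_i)\ge\beta>0$.
Then some walk in $H$ of length at most $8t\sqrt{m/\beta}$ meets all these sets.
\end{lemma}

Such a walk is too long to be a branch set of a shallow minor. We therefore add shortcuts, as in the construction of shallow-light trees~\cite{kry}.

\begin{lemma}\label{lemma-tree}
Let $H$ be a $(\mu,t)$-expander, let $b\ge1$ be an integer, and let $v$ be a vertex with $\mu(v)\ge2^{-b}$.
Let $U_1,\ldots,U_m\subseteq V(H)$ satisfy $\mu(U_i)\ge\beta\ge2^{1-b}$. Then there is a set $S$ containing $v$ and meeting each $U_i$
such that $H[S]$ has radius at most $4tb$ and $|S|\le3tb+23t\sqrt{m/\beta}$.
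\end{lemma}
\begin{proof}
By Lemma~\ref{lemma-dist}, the vertices of positive cost lie in one component, so we can assume that $H$ is connected.
Let $l=2tb$, and call a vertex \emph{near} if its distance from $v$ is at most $l$. By Lemma~\ref{lemma-dist}, the other vertices have total cost less than
$2^{-b}\le\beta/2$. Hence Lemma~\ref{lemma-walk} gives a walk of length $\Lambda\le8t\sqrt{2m/\beta}$ that visits a near vertex of each $U_i$.

Split the walk into at most $\Lambda/l+1$ segments of at most $l$ consecutive vertices. Discard the segments with no near vertex, and join each remaining one
to $v$ by a path of length at most $l$. Let $S$ consist of $v$ and the vertices of these segments and paths. Then $H[S]$ has radius at most $2l$, and
\[|S|\le1+(\Lambda+1)+(l-1)(\Lambda/l+1)\le2\Lambda+l+1\le23t\sqrt{m/\beta}+3tb.\qedhere\]
\end{proof}

\section{Reducing the number of outliers}

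We first balance the separator with respect to the costs themselves. For $\varepsilon>0$, let $\zeta(G,\varepsilon)$ be the least $q$ such that
for every cost assignment $\rho$, there is a $\rho$-balanced separator $C$ in $G$ and a set $Z\subseteq C$ with $|Z|\le q$ and
$\rho(C\setminus Z)\le\varepsilon\rho(G)$. This number is at most $|V(G)|$ and non-increasing in $\varepsilon$.
Extending costs by zero shows that $\zeta(H,\varepsilon)\le\zeta(G,\varepsilon)$ for $H\subseteq G$.

\begin{lemma}\label{lemma-weights}
Let $t\ge1$ be an integer and let $\varepsilon_i=\tfrac1{6t}(5/4)^i$ for $i\ge0$. Every graph $G$ satisfies
$\eta(G,t)\le\sum_{i:\,\varepsilon_i<1}\zeta(G,\varepsilon_i)$.
\end{lemma}
\begin{proof}
Fix $w$ and $\rho$, and let $G_0=G$. Given $G_i$, choose a $\rho$-balanced separator $C_i$ of $G_i$ and $Z_i\subseteq C_i$ with
$|Z_i|\le\zeta(G,\varepsilon_i)$ and $\rho(C_i\setminus Z_i)\le\varepsilon_i\rho(G_i)$; when $\varepsilon_i\ge1$, take $C_i=V(G_i)$ and $Z_i=\emptyset$.
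At most one component of $G_i-C_i$ has weight greater than $\tfrac23w(G)$. If there is one, call it $G_{i+1}$, and otherwise stop.
The union of the sets $C_i$ is a $w$-balanced separator in $G$. Since $\rho(G_i)\le(2/3)^i\rho(G)$, we have
$\sum_i\rho(C_i\setminus Z_i)\le\tfrac1{6t}\sum_i(5/6)^i\rho(G)\le\rho(G)/t$.
\end{proof}

We now come to the key step, which turns a bound on the number of outliers into a better one.
Following~\cite{plotkin,weighted}, we build a shallow clique minor while cutting off sets with cheap boundary, and we enlarge
its branch sets as in~\cite{ast,le,cls}. The new ingredient is part (b) of the proof. If all remaining vertices are cheap, then we can afford
to pay for the outliers of the known bound. Otherwise, the next branch set can be grown from an expensive vertex.
As a result, the depth of the minor is logarithmic in the known bound, rather than in the number of vertices.

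\begin{theorem}\label{thm-key}
Let $G$ be a graph, let $t,h,b\ge1$ be integers, and let $\varepsilon\ge1/t$ and $0<\delta\le\tfrac1{4t}$. Suppose that $K_{h+1}$ is not a depth-$6tb$ minor of $G$
and that $\delta2^b\ge\max\bigl(2h,\zeta(G,\varepsilon)\bigr)$. Then
$$\zeta(G,\varepsilon+2\delta)\le24h^2\sqrt{t/\delta}+3htb.$$
\end{theorem}
\begin{proof}
Let $\rho$ be a cost assignment. If $\rho(G)=0$, then $V(G)$ is a suitable separator, so assume that $\rho(G)=1$.
Let $s=24h\sqrt{t/\delta}+3tb$ and $\beta=t\delta/h$, and note that $2^{1-b}\le\beta\le1/4$.

We maintain a partition of $V(G)$ into sets $A,R,S_1,\ldots,S_m$, together with subsets $B\subseteq A$ and $D_i\subseteq S_i$.
Writing $C=B\cup D_1\cup\ldots\cup D_m$, we require that
\begin{itemize}
\item[(i)] $N_G(R)\subseteq C$ and $\rho(R\cup C)\ge1/3$,
\item[(ii)] $\rho(B)\le\rho(A)/t$,
\item[(iii)] for each $i$, $|D_i|\le s$ or $\rho(D_i)\le\delta/h$,
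\item[(iv)] any two of the sets $S_1,\ldots,S_m$ are joined by an edge, and
\item[(v)] for each $i$ there is an integer $a_i\ge0$ such that $G[S_i]$ has radius at most $5tb+a_i$ and $\rho(S_i)\ge2^{-b}(1+1/t)^{a_i}$.
\end{itemize}
Initially $R=V(G)$, $A=B=\emptyset$ and $m=0$.

Since $\rho(S_i)\le1$, (v) gives $a_i\le tb$. By (iv), the sets $S_i$ thus form a clique minor of depth $6tb$, and so $m\le h$.
Let $Z$ be the union of those sets $D_i$ that have size at most $s$. By (ii) and (iii),
\begin{equation}\label{eq-cost}
|Z|\le hs\qquad\text{and}\qquad\rho(C\setminus Z)\le\varepsilon\rho(A)+\delta.
\end{equation}
By (i), each component of $G-C$ either lies in $R$ or has cost at most $2/3$.
In each step, we let $H=G[R]$ and use the first of the following rules that applies.
\begin{itemize}
\item[(a)] If $\rho(R)\le2/3$, we stop. The set $C$ is a $\rho$-balanced separator, and (\ref{eq-cost}) gives the required bounds.

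\item[(b)] If every vertex of $R$ has cost less than $2^{-b}$, we also stop. Choose a $\rho$-balanced separator $C'$ of $H$ and $Z'\subseteq C'$ with
$\rho(C'\setminus Z')\le\varepsilon\rho(R)$ and $|Z'|\le\zeta(G,\varepsilon)\le\delta2^b$. Then $\rho(Z')\le\delta$.
The set $C\cup C'$ is a $\rho$-balanced separator of $G$, and by (\ref{eq-cost}),
$$\rho\bigl((C\cup C')\setminus Z\bigr)\le\varepsilon\rho(A)+\varepsilon\rho(R)+2\delta\le\varepsilon+2\delta.$$

\item[(c)] Let $\mu$ be the restriction of $\rho/\rho(R)$ to $R$. If $H$ is not a $(\mu,t)$-expander, choose $X\subseteq R$ with $\rho(X)\le\rho(R)/2$ and
$\rho(N_H(X))<\rho(X)/t$. Move $X\cup N_H(X)$ from $R$ to $A$ and add $N_H(X)$ to $B$. This preserves (ii).
The new set $R\cup C$ contains $V(H)\setminus X$, whose cost exceeds $1/3$, and so (i) is preserved as well. The other conditions are not affected.

\item[(d)] For each $i$, let $U_i$ consist of the vertices of $R$ at distance at most $t$ from $S_i$ in $G[R\cup S_i]$. Suppose that $\rho(U_i)<\beta$ for some $i$.
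Let $L_j$ be the set of vertices at distance exactly $j$ from $S_i$ in $G[R\cup S_i]$, and let $W_j=S_i\cup L_1\cup\ldots\cup L_j$.
Take the smallest $j\ge1$ such that
$$\rho(L_j)<\rho(W_{j-1})/t\qquad\text{or}\qquad\rho(L_j)\le\delta/h.$$
Since $\rho(U_i)<t\delta/h$, we have $j\le t$. Replace $R$ by $R\setminus W_j$.

If the first inequality holds, add $W_j$ to $A$, add $L_j$ to $B$, and drop $S_i$ and $D_i$ from the list; this preserves (ii).
Otherwise, replace $S_i$, $D_i$ and $a_i$ by $W_j$, $L_j$ and $a_i+j$. Then (iii) holds by the second inequality. The first one fails for all of $1,\ldots,j$,
and so $\rho(W_j)\ge(1+1/t)^j\rho(W_0)$. This gives (v) and shows that $R$ has become smaller.

In both cases, all neighbors of the new set $R$ in $W_j$ belong to $L_j$, and this set has cost at least $2/3-\beta>1/3$. Hence (i) holds.
The remaining conditions are clearly preserved.

\item[(e)] Otherwise, $H$ is a $(\mu,t)$-expander, it has a vertex $v$ with $\mu(v)\ge\rho(v)\ge2^{-b}$, and $\mu(U_i)\ge\rho(U_i)\ge\beta$ for all $i$.
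Let $S\subseteq R$ be the set given by Lemma~\ref{lemma-tree}. As $m\le h$, we have $|S|\le3tb+23h\sqrt{t/\delta}$.
For each $i$, add to $S$ a path in $H$ of length less than $t$ from $S\cap U_i$ to a neighbor of $S_i$.
This adds at most $ht\le h\sqrt{t/\delta}$ vertices. The resulting set $S_{m+1}$ has size at most $s$, induces a subgraph of radius at most $5tb$, and contains $v$.
Remove it from $R$, and set $D_{m+1}=S_{m+1}$ and $a_{m+1}=0$. The set $R\cup C$ does not change, and (i)--(v) hold.
\end{itemize}
Each of (c), (d) and (e) decreases $2|R|+m$. Therefore, we eventually stop in (a) or (b), with at most $hs$ outliers.
\end{proof}

As in~\cite{weighted}, we iterate, starting from the trivial bound $\zeta(G,\varepsilon)\le|V(G)|$. Here, however, the number of iterations does not affect the result.

\begin{proof}[Proof of Theorem~\ref{thm-poly}]
All implicit constants depend only on $c$ and $k$. Let $K=2k+2$, and for an integer $t\ge2$, let
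$$b=\lceil(K+2)\log(2t)\rceil,\qquad h=\lfloor2c(12tb+1)^k\rfloor+1,\qquad Q(t)=96h^2t+6htb.$$
The clique $K_{h+1}$ has density $h/2$, so it is not a depth-$12tb$ minor of $G$. Since $k>0$, we have $Q(t)=O(t^{2k+1}\log^{2k}t)$.
Choose $t_0\ge2$, depending only on $c$ and $k$, such that $Q(t)\le t^K$ for all $t\ge t_0$.

We claim that for $t\ge t_0$,
$$\text{if }\zeta\bigl(G,\tfrac1{2t}\bigr)\le(2t)^K,\text{ then }\zeta\bigl(G,\tfrac1t\bigr)\le Q(t)\le t^K.$$
To see this, apply Theorem~\ref{thm-key} with $2t$ in place of $t$, $\varepsilon=\tfrac1{2t}$ and $\delta=\tfrac1{8t}$. This is possible because
$\delta2^b\ge(2t)^K\ge Q(t)\ge2h$, and it gives $\zeta\bigl(G,\tfrac3{4t}\bigr)\le Q(t)$.

The premise of the claim is true when $t\ge|V(G)|$. By downward induction, $\zeta(G,1/t)\le Q(t)$ for every $t\ge t_0$.
By monotonicity, $\zeta(G,\varepsilon)=O\bigl(\varepsilon^{-2k-1}\log^{2k}(2/\varepsilon)\bigr)$ for $0<\varepsilon<1$.
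The sum in Lemma~\ref{lemma-weights} is thus dominated by a geometric series, and $\eta(G,t)=O(t^{2k+1}\log^{2k}t)$.
\end{proof}

For subexponential expansion, we let $\varepsilon$ change much more slowly.

\begin{proof}[Proof of the first part of Theorem~\ref{thm-subexp}]
By Lemma~\ref{lemma-weights}, it suffices to bound $\zeta(G,2/t)$ in terms of $f$ and $t$. For an integer $b\ge1$, let $\delta_b=2^{-b/2}$,
$\varepsilon_b=1/t+2\sum_{j>b}\delta_j$ and $h_b=\lfloor2f(6tb)\rfloor+1$. For fixed $t$ we have $h_b=2^{o(b)}$.
Hence there exists $b_0\ge1$, depending only on $f$ and $t$, such that $\varepsilon_{b_0}\le2/t$ and every $b>b_0$ satisfies
$$\delta_b\le\tfrac1{4t},\qquad2h_b\le2^{b/2},\qquad24h_b^2\sqrt t\,2^{b/4}+3h_btb\le2^{(b-1)/2}.$$
For $b>b_0$, Theorem~\ref{thm-key} shows that $\zeta(G,\varepsilon_b)\le2^{b/2}$ implies $\zeta(G,\varepsilon_{b-1})\le2^{(b-1)/2}$.
The former inequality holds once $2^{b/2}\ge|V(G)|$, and consequently $\zeta(G,2/t)\le2^{b_0/2}$.
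\end{proof}

\section{Grids glued along an expander}

The graphs in this section are grid-like graphs on surfaces of large genus, in the spirit of the lower bound of Gilbert, Hutchinson and Tarjan~\cite{ght}.
There is a constant $0<\alpha\le1$ such that for every sufficiently large even $m$, some $3$-regular graph $F$ with $m$ vertices satisfies
$|N_F(X)|\ge\alpha|X|$ whenever $|X|\le m/2$, see~\cite{bollobas}. Let $L\ge1$ be an integer. For each $x\in V(F)$, take a grid $\Gamma_x$ with $3L\times3L$ vertices.
A \emph{port} of $\Gamma_x$ consists of the middle $L$ vertices of one of its sides. Assign distinct ports to the three edges at $x$,
and for each edge of $F$, join its two ports by a perfect matching that respects their order. The resulting graph $G_{m,L}$ has $9mL^2$ vertices.

\begin{lemma}\label{lemma-gridexp}
For every $r\ge0$, we have $\nabla_r(G_{m,L})\le\min\bigl(6\sqrt m,\,250\cdot2^{6r/L}\bigr)$.
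\end{lemma}
\begin{proof}
For non-empty $X\subseteq V(F)$, let $G_X$ be the subgraph induced by the grids $\Gamma_x$ with $x\in X$. Draw these grids in the sphere and route each
matching over its own handle, twisted if necessary. This embeds $G_X$ in a surface of Euler genus at most $3|X|$. By Euler's formula, a $p$-vertex minor of $G_X$
has density at most $\min(p/2,3+9|X|/p)\le6\sqrt{|X|}$. Taking $X=V(F)$ gives the first bound.

A path from $\Gamma_x$ to $\Gamma_y$ has length at least $(d_F(x,y)-1)L$. Indeed, for $0<a<d_F(x,y)$, just before the path first enters a grid at distance $a+1$ from $x$ in $F$,
it crosses a grid at distance $a$ between two different ports, which takes at least $L$ steps.

Let $X(x)$ be the ball in $F$ with center $x$ and radius $1+\lfloor(4r+1)/L\rfloor$. It has at most $\nu=12\cdot2^{4r/L}$ vertices.
Given a depth-$r$ minor $M$, let $M_x$ be its subgraph induced by the branch sets contained in $G_{X(x)}$. The union of two adjacent branch sets has diameter
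at most $4r+1$, so each edge of $M$ lies in some $M_x$. Each vertex of $M$ lies in at most $\nu$ of these subgraphs. Therefore
\[|E(M)|\le\sum_x6\sqrt\nu\,|V(M_x)|\le6\nu^{3/2}|V(M)|\le250\cdot2^{6r/L}|V(M)|.\qedhere\]
\end{proof}

\begin{lemma}\label{lemma-gridsep}
Every balanced separator of $G_{m,L}$ has size at least $\alpha mL/20$. For $t\ge360L/\alpha$, this is at least $|V(G_{m,L})|/t+\alpha mL/40$.
\end{lemma}
\begin{proof}
Suppose that $|C|<\alpha mL/20$, and let $X_0$ be the set of $x\in V(F)$ such that $\Gamma_x$ contains at least $L/2$ vertices of $C$. Then $|X_0|<\alpha m/10$.
By the choice of $F$, a union of components of $F-X_0$ with at most $m/2$ vertices has fewer than $m/10$ vertices. If all components had fewer than $m/10$ vertices,
some union of them would have between $m/10$ and $m/5$. Hence one component $F'$ has more than $m/2$ vertices. The others have fewer than $m/10$ in total,
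and so $|V(F')|>4m/5$.

For $x\in V(F')$, let $\Gamma'_x$ be the union of the rows and columns of $\Gamma_x$ that avoid $C$. This graph is connected, it has at least $9L^2-L^2/4$ vertices,
and it contains more than half of each port. In particular, $\Gamma'_x$ and $\Gamma'_y$ are joined by an edge whenever $xy\in E(F')$.
Thus one component of $G_{m,L}-C$ contains more than a fraction $\tfrac45\cdot\tfrac{35}{36}>\tfrac23$ of all vertices.
The last claim holds since $9mL^2/t\le\alpha mL/40$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lower} and of the second part of Theorem~\ref{thm-subexp}]
For large $t$, let $L=\lfloor\alpha t/360\rfloor$ and let $m$ be the smallest even integer with $m\ge(L\log L)^{2k}$.
The graph $G=G_{m,L}$ has the number of vertices stated in Theorem~\ref{thm-lower}, and Lemma~\ref{lemma-gridsep} gives the bound on its separators.
By Lemma~\ref{lemma-gridexp}, $\nabla_r(G)\le250\cdot2^6$ when $r\le L$, and $\nabla_r(G)\le250L^k\le250r^k$ when $L<r\le\tfrac k6L\log L$.
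When $r>\tfrac k6L\log L$, we have $\nabla_r(G)\le6\sqrt m\le12(6r/k)^k$. This proves Theorem~\ref{thm-lower}.

For Theorem~\ref{thm-subexp}, fix $L=\lceil6/\gamma\rceil$ and $t=\lceil360L/\alpha\rceil$. The expansion of $G_{m,L}$ is bounded by $250\cdot2^{\gamma r}$,
while $\eta(G_{m,L},t)\ge\alpha mL/40$ tends to infinity with $m$.
\end{proof}

\section{Fragility and strong coloring numbers}

To prove Theorem~\ref{thm-frag}, we start from a large clique and repeatedly double the depth at which it appears as a minor.
Subdividing the edges would achieve this, but it would also make the clique cheap to destroy. We describe an operation that doubles the depth
and almost preserves the price.

An \emph{$\ell$-system} is a bipartite graph $I$ with non-empty parts, whose elements are called \emph{points} and \emph{blocks}, such that every block has degree $\ell$.
Let $G(I)$ be the graph on the points in which two points are adjacent when they have a common neighbor in $I$.
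Let $\varphi_d(I)$ be the maximum of $|E(F)|/|E(I)|$ over the subgraphs $F\subseteq I$ of treewidth at most $d$.

Given an $\ell$-system $I$ with point set $P$ and an integer $T\ge2$, we define a $T$-system $I^{(T)}$ as follows.
\begin{itemize}
\item Its points are the pairs $(\sigma,x)$, where $x\in P$ and $\sigma$ is a possibly empty sequence of fewer than $T$ blocks of $I$.
\item Its blocks are the sequences $z=(Q_1x_1,\ldots,Q_Tx_T)$ of edges of $I$, where $Q_i$ is a block and $x_i$ is a point.
The neighbors of $z$ are the points $z_i=(Q_1\ldots Q_{i-1},x_i)$ for $i=1,\ldots,T$.
\end{itemize}
Thus the copies $P_\sigma=\{\sigma\}\times P$ of $P$ are arranged in a tree with $T$ levels, and a block has one neighbor on each level of a branch.
For a sequence $\sigma$ of at most $T$ blocks, let $W(\sigma)$ consist of the points $(\sigma',x)$ such that $\sigma$ is a prefix of $\sigma'$,
and of the blocks $z$ such that $\sigma$ is a prefix of $Q_1\ldots Q_T$. When $\sigma$ has length less than $T$, the definition immediately gives two properties.
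\begin{itemize}
\item[(W1)] $W(\sigma)$ is the disjoint union of $P_\sigma$ and the sets $W(\sigma Q)$ over all blocks $Q$ of $I$. No edge joins two different sets $W(\sigma Q)$,
and the neighbors of $W(\sigma Q)$ in $P_\sigma$ belong to $\{\sigma\}\times N_I(Q)$.
\item[(W2)] $W(\sigma)$ has at most $T\ell$ neighbors outside of it, and they are all points whose sequences are shorter than $\sigma$.
\end{itemize}

\begin{lemma}\label{lemma-scol}
For every $\ell$-system $I$ and $r\ge0$, we have
$$\scol_r\bigl(G(I^{(T)})\bigr)\le\scol_{\lfloor r/2\rfloor}(G(I))+T\ell.$$
\end{lemma}
\begin{proof}
Let $\prec$ be an ordering of $P$ that attains $\scol_{\lfloor r/2\rfloor}(G(I))$. List the sets $P_\sigma$ one after another by non-decreasing length of $\sigma$,
and order each of them by $\prec$. Consider a path in $G(I^{(T)})$ of length at most $r$ from $v=(\sigma,x)$ to a vertex $u$ not greater than $v$,
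with all internal vertices greater than $v$. If it leaves $W(\sigma)$, then by (W2) it ends immediately, and there are at most $T\ell$ such ends $u$.

Otherwise, $u=(\sigma,y)$ for some $y\in P$. Each block has at most one neighbor in $P_\sigma$, so $P_\sigma$ is independent in $G(I^{(T)})$.
Hence the path takes at least two steps between consecutive visits to $P_\sigma$. By (W1), it stays in a single set $W(\sigma Q)$ in the meantime,
and so the two visited points correspond to neighbors of $Q$ in $I$. The visits thus trace a path of length at most $r/2$ in $G(I)$,
which shows that $y\in\reach^\prec_{\lfloor r/2\rfloor}(x)$.
\end{proof}

\begin{lemma}\label{lemma-loss}
For every $\ell$-system $I$ and $d\ge1$, we have
$$\varphi_d\bigl(I^{(T)}\bigr)\le\varphi_d(I)+\frac1T+\sqrt{\frac{\ln T}{2T}}.$$
\end{lemma}
\begin{proof}
Let $F$ be a spanning subgraph of $I^{(T)}$ of treewidth at most $d$. For a sequence $\sigma$ of length less than $T$ and a block $Q$ of $I$,
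choose a component of $F[W(\sigma Q)]$ with the largest number of $F$-neighbors in $P_\sigma$, and write this number as $\ell\,\theta(\sigma Q)$.
Fix $\sigma$ and contract the chosen component for each $Q$. By (W1), we see that $F$ has a minor isomorphic to a subgraph of $I$ with $\ell\sum_Q\theta(\sigma Q)$ edges.
This minor has treewidth at most $d$, and therefore
\begin{equation}\label{eq-theta}
\text{the average of $\theta(\sigma Q)$ over all blocks $Q$ is at most $\varphi_d(I)$.}
\end{equation}

Let $z=(Q_1x_1,\ldots,Q_Tx_T)$ be a uniformly random block of $I^{(T)}$, and let $\theta_i=\theta(Q_1\ldots Q_i)$. The blocks $Q_i$ are independent and uniform,
so $\EE\theta_i\le\varphi_d(I)$ by (\ref{eq-theta}). Given these blocks, the points $x_i\in N_I(Q_i)$ are independent and uniform.

For $i<j$, let $D_{ij}$ be the component of $F[W(Q_1\ldots Q_i)]$ containing $z_j$. Let $X_{ij}=1$ if $z_i$ has an $F$-neighbor in $D_{ij}$, and $X_{ij}=0$ otherwise.
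Let $Y_j=\sum_{i<j}(X_{ij}-\theta_i)$; in particular, $Y_1=0$. If $zz_i,zz_j\in E(F)$, then $z$ belongs to $D_{ij}$, and so $X_{ij}=1$.
Considering the largest $j$ with $zz_j\in E(F)$, if there is one, we obtain
\begin{equation}\label{eq-deg}
\deg_F(z)\le1+\sum_{i=1}^T\theta_i+\max_jY_j.
\end{equation}

Fix $j$, and condition on $Q_1,\ldots,Q_T$ and $x_j$. This determines the numbers $\theta_i$ and the components $D_{ij}$. For $i<j$, the variable $X_{ij}$ then depends only on $x_i$,
so these variables are independent, and the mean of $X_{ij}$ is at most $\theta_i$. By Hoeffding's lemma~\cite{hoeffding}, a random variable $X$ with values in $[0,1]$ satisfies
$\EE e^{\lambda(X-\EE X)}\le e^{\lambda^2/8}$. Hence $\EE e^{\lambda Y_j}\le e^{\lambda^2T/8}$ for all $\lambda>0$, and this remains true without the conditioning.
For $\lambda=\sqrt{8\ln T/T}$, Jensen's inequality gives
$$\EE\max_jY_j\le\frac1\lambda\ln\sum_{j=1}^T\EE e^{\lambda Y_j}\le\frac{\ln T}\lambda+\frac{\lambda T}8=\sqrt{\frac{T\ln T}2}.$$
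Since $|E(F)|/|E(I^{(T)})|=\EE\deg_F(z)/T$, the lemma follows from (\ref{eq-deg}).
\end{proof}

The loss in Lemma~\ref{lemma-loss} does not depend on $I$, and so we can make the losses summable.

\begin{proof}[Proof of Theorem~\ref{thm-frag}]
Let $\ell=\lceil4/\varepsilon\rceil$ and $T_j=\lceil(j+j_0)^{5/2}\rceil$ for $j\ge0$, where $j_0$ depends only on $\varepsilon$ and is so large that $T_0\ge\ell$ and
$$\sum_{j\ge0}\Bigl(\frac1{T_j}+\sqrt{\frac{\ln T_j}{2T_j}}\Bigr)\le\frac\varepsilon2.$$
Let $J=d\ell^3+1$, and let $I_J$ be the $\ell$-system with $J$ points and with one block for each set of $\ell$ points.

Consider a subgraph $F\subseteq I_J$ of treewidth at most $d$. For each block of degree at least two in $F$, select a pair of its $F$-neighbors.
The selected pairs form a minor of $F$, so there are at most $dJ$ distinct ones. Each pair lies in a fraction $\tfrac{\ell(\ell-1)}{J(J-1)}$ of the blocks.
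Hence the fraction of blocks of degree at least two in $F$ is at most $d\ell^2/(J-1)=1/\ell$, and $\varphi_d(I_J)\le2/\ell\le\varepsilon/2$.

For $j=J-1,\ldots,0$, let $I_j=I_{j+1}^{(T_j)}$. By Lemma~\ref{lemma-loss}, $\varphi_d(I_0)\le\varepsilon$. Let $G=G(I_0)$, and let $\rho(v)$ be the degree of $v$ in $I_0$.
Suppose that $\tw(G[Y])<d$. The neighbors in $Y$ of any block form a clique, and thus lie in one bag of an optimal tree decomposition of $G[Y]$.
Attaching a leaf bag for each block shows that the edges of $I_0$ incident with $Y$ form a graph of treewidth at most $d$.
There are $\rho(Y)$ of these edges, and so $\rho(Y)\le\varepsilon|E(I_0)|=\varepsilon\rho(G)$.

Finally, given $r\ge0$, let $a=\min\bigl(J,\lceil\log(r+1)\rceil\bigr)$. The blocks of $I_{j+1}$ have degree at most $T_{j+1}$, so Lemma~\ref{lemma-scol} gives
$$\scol_r(G)\le\scol_{\lfloor r/2^a\rfloor}(G(I_a))+\sum_{j<a}T_jT_{j+1}.$$
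If $a=J$, the first term is at most $a$, since $G(I_J)$ has $J$ vertices. Otherwise $\lfloor r/2^a\rfloor=0$ and this term equals $1$.
The sum is $O(a^6)$, with a constant depending only on $\varepsilon$. Therefore $\scol_r(G)=O(\log^6(r+2))$.
\end{proof}

We have not optimized the exponent $6$, and we do not know its best value. It cannot be less than $1$.

\begin{lemma}
Let $f(r)=o(\log r)$. The class of graphs $G$ such that $\scol_r(G)\le f(r)$ for all $r$ is fractionally treewidth-fragile.
\end{lemma}
\begin{proof}
Given $t$, choose $J\ge1$ with $f(2^J)\le J/t$, and let $\prec$ attain $\scol_{2^J}(G)$. Choose $s\in\{1,2,4,\ldots,2^{J-1}\}$ uniformly at random, and let $X$ be the set
of vertices $v$ with $\reach^\prec_s(v)\ne\reach^\prec_{2s}(v)$. The sets $\reach^\prec_{2^j}(v)$ for $0\le j\le J$ are nested and have size at most $J/t$, so $v\in X$ with probability at most $1/t$.

Let $H\supseteq G-X$ be obtained by joining each $v\notin X$ to the other vertices of $\reach^\prec_s(v)\setminus X$. If $u\prec u'\prec v$ and $uv,u'v\in E(H)$,
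then combining the two paths from $v$ shows that $u\in\reach^\prec_{2s}(u')=\reach^\prec_s(u')$. Thus the smaller neighbors of each vertex of $H$ form a clique.
Hence $H$ is chordal with clique number at most $J/t$, and $\tw(G-X)<J/t$.
\end{proof}

\section*{Appendix}

We prove Lemma~\ref{lemma-walk}. The argument is a dual form of the transport argument of~\cite{cls}.
Call a function $f:V(H)\to\mathbb{R}$ \emph{Lipschitz} if $|f(x)-f(y)|\le1$ for every edge $xy$.

\begin{lemma}\label{lemma-var}
Every Lipschitz function $f$ on a $(\mu,t)$-expander has variance at most $6t^2$ with respect to $\mu$.
\end{lemma}
\begin{proof}
Let $M$ be a median of $f$, let $a\ge0$ be an integer, and let $X=\{x:f(x)>M+at\}$. Since $f>M$ on $X^{at}$, we have $\mu(X^{at})\le1/2$,
and (\ref{eq-grow}) gives $\mu(X)\le2^{-a-1}$. The same applies to $-f$, so $|f-M|>at$ holds with probability at most $2^{-a}$.
Consequently, the mean of $(f-M)^2$ is at most $t^2\sum_{a\ge0}(2a+1)2^{-a}=6t^2$.
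\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma-walk}]
For $A\subseteq\{1,\ldots,m\}$, let $f_A(x)$ be the minimum length of a walk that starts in $x$ and meets $U_i$ for all $i\in A$.
This function is Lipschitz. Let $g(A)=\sum_x\mu(x)f_A(x)$ be its mean. Choose $A$ by including each index independently with probability $p$, and let $\Phi(p)=\EE g(A)$.
Then $\Phi$ is a polynomial with $\Phi(0)=0$, and it suffices to show that $\Phi(1)\le8t\sqrt{m/\beta}$.

Let $0<p<1$. Let $\chi_i=1-p$ if $i\in A$ and $\chi_i=-p$ otherwise. Differentiating $p^{|A|}(1-p)^{m-|A|}$ gives
$$p(1-p)\Phi'(p)=\sum_{i=1}^m\EE[\chi_ig(A)].$$
Let $\psi_i$ equal $1/\mu(U_i)$ on $U_i$ and $0$ elsewhere, so that $\sum_x\mu(x)\psi_i(x)=1$ and $\sum_x\mu(x)\psi_i(x)^2\le1/\beta$.
For $x\in U_i$, the value $f_A(x)$ does not depend on whether $i\in A$, and thus $\EE[\chi_if_A(x)]=0$. It follows that
$$p(1-p)\Phi'(p)=\EE\sum_x\mu(x)\bigl(g(A)-f_A(x)\bigr)\sum_{i=1}^m\chi_i\psi_i(x).$$
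The variables $\chi_i$ are independent, with mean $0$ and variance $p(1-p)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lemma-var},
the right-hand side is at most $\sqrt{6t^2}\cdot\sqrt{p(1-p)m/\beta}$. Therefore,
\[\Phi(1)\le t\sqrt{6m/\beta}\int_0^1\frac{dp}{\sqrt{p(1-p)}}=\pi t\sqrt{6m/\beta}\le8t\sqrt{m/\beta}.\qedhere\]
\end{proof}

\end{document}
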